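\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\F{\mathbb F}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fl{\mathfrak l}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
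\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}

\title[Words in cocompact lattices]{Words have bounded width in cocompact lattices of types $B$, $C$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every word has finite width in every cocompact lattice of a simple linear Lie group of type $B$, $C$ or $D$ and of real rank at least 128. We also prove a uniform version. There is an absolute constant $C$ such that, for a non-trivial word $w$ and large $n$, the products of $C$ values of $w$ in any cocompact lattice of $\Sp_{2n}(\R)$ or $\SO(n,n+1)$ contain a finite-index subgroup. For an explicit family of cocompact lattices, these products exhaust the lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be an element of the free group $F_d$ and let $\Gamma$ be a group. We write
\[
w(\Gamma)=\{w(g_1,\ldots,g_d)^{\pm1}\mid g_i\in\Gamma\},
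\]
and we write $\Com(\Gamma)$ for the set of commutators in $\Gamma$. If $X\subseteq\Gamma$ contains $1$, then $X^k$ is the set of products of at most $k$ elements of $X$. The width of $w$ in $\Gamma$ is the least $k$ for which $w(\Gamma)^k$ is a subgroup.

In several families of simple groups, a fixed non-trivial word has width at most two as soon as the group is large. This was proved for finite simple groups by Larsen, Shalev and Tiep \cite{LST11}, and for classical compact Lie groups by Hui, Larsen and Shalev \cite{HLS}. For lattices, the answer depends on the rank. In rank one, widths are infinite apart from trivial cases \cite{BBF}. In higher rank, Burger and Monod \cite{BM} asked whether the commutator width is always finite, and Avni and Meiri \cite[Conjecture 1.8]{AM20} conjectured that every word has finite width.

For $\SL_n(\Z)$, Avni and Meiri \cite{AM19} proved much more: if $n$ is large with respect to $w$, then every element is a product of 87 values of $w$. Gvozdevsky \cite{Gv} bounded widths in other Chevalley groups. These proofs rest on bounded generation by unipotent elements. A cocompact lattice has no such elements, and in fact is not boundedly generated \cite{CRRZ}. The paper \cite{AM19} asks two questions about cocompact lattices of higher rank: whether words have finite width in them, and whether a bound like 87 holds for them. The closest earlier work is \cite{AM23}, where finite width is proved for many anisotropic spin groups. That result assumes the Generalized Riemann Hypothesis, and its constants depend on the group.

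We address both questions, unconditionally, for types $B$, $C$ and $D$. The Lie groups in question are those locally isomorphic to $\SO(p,q)$, $\SO^*(2n)$, $\Sp_{2n}(\R)$, $\Sp(p,q)$, $\SO_n(\C)$ or $\Sp_{2n}(\C)$. Since exceptional groups have small rank, our first result covers all simple linear Lie groups of large real rank outside type $A$.

\begin{theorem}\label{thm:finite}
Let $\Gamma$ be a cocompact lattice in a connected simple linear Lie group of type $B$, $C$ or $D$ and of real rank at least $128$. Then every word has finite width in $\Gamma$.
\end{theorem}

Our second result is the cocompact counterpart of the theorem on $\SL_n(\Z)$. Let $K\ne\Q$ be a totally real field of odd degree. Let $D$ be a quaternion algebra over $K$ that is split at all primes and at exactly one real place, and let $O_D$ be a maximal order in $D$. Then
\[
\Gamma_n=\{g\in \mathrm M_n(O_D)\mid \bar g^{\,T}g=1\}
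\]
is a cocompact lattice in $\Sp_{2n}(\R)$. For example, if $K=\Q(\cos\frac{2\pi}7)$, then $\Gamma_1/\{\pm1\}$ is the $(2,3,7)$ triangle group.

\begin{theorem}\label{thm:every}
There is an absolute constant $C$ with the following property. For every non-trivial word $w$ there is $n_w$, independent of $K$, such that $\Gamma_n=w(\Gamma_n)^C$ whenever $n\ge n_w$.
\end{theorem}

In a general lattice, $w(\Gamma)$ may generate a proper subgroup, so a statement about all lattices has to allow a passage to finite index. For $w\neq1$ and $m\ge32$, let $\kappa(w,m)$ be the least $k$ such that, for all $j\ge m$, every element of the compact groups $\Spin(j)$ and $\Sp(j)$ is a product of $k$ elements of the form $w(g_1,\ldots,g_d)$. By \cite[Theorem 1.1]{HLS}, two elements suffice when $j$ is large. Each of the remaining groups is covered by a power of any non-central conjugacy class, so $\kappa(w,m)$ is finite. For the commutator word, $\kappa=1$ by Got\^o's theorem. The two results above follow from the next one.

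\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a cocompact lattice in a connected simple linear Lie group of type $B_n$, $C_n$ or $D_n$ and of real rank $r\ge128$. If $w$ is a non-trivial word and
\[
k\ \ge\ C\cdot\kappa(w,r/4)\cdot n/r,
\]
then $w(\Gamma)^k$ contains a finite-index subgroup of $\Gamma$.
\end{theorem}

In particular, suppose that the Lie group is split or complex, and that its rank is large with respect to $w$. Then $k=2C$ works for all of its cocompact lattices.

\begin{remark}
The rank has to be large with respect to $w$ for an absolute bound to hold. Indeed, $\Gamma$ is virtually a dense subgroup of a compact Lie group, and there are words all of whose values in that group are arbitrarily close to the identity \cite{Th}. This obstruction was pointed out in \cite{AM19}.
\end{remark}

\begin{remark}
We do not prove the conjecture of Avni and Meiri in full. Our argument says nothing about type $A$, about groups of small rank, or about lattices in products. The constants come from an ultraproduct and are not explicit.
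\end{remark}

We now outline the proof. Each of our lattices comes from a form on a vector space $V$, which is definite at all archimedean places but one. Let $G_V$ be the corresponding simply connected group, and call $V$ \emph{balanced} if the form is hyperbolic at the remaining place. Precise definitions are in \S\ref{sec:frames}. Most of the work goes into the following statement about commutators.

\begin{theorem}\label{thm:commutators}
There is an absolute constant $C$ such that, if $V$ is balanced of dimension at least $128$ and $\Gamma$ is a congruence subgroup of $G_V$, then $C$ translates of $\Com(\Gamma)^C$ cover some congruence subgroup of $G_V$.
\end{theorem}

In \S\ref{sec:frames} we show that boundedly many word values suffice to push an element into the group of a subspace of proportional dimension. This is a quantitative form of Kneser's geometric method \cite{Kn79}, with a long frame in place of a single vector.

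In \S\ref{sec:rational} and \S\ref{sec:fixed} we prove the assertion of Theorem \ref{thm:commutators} in dimension 32, uniformly in the number field, the form and the level. The idea of turning such a bound into a metaplectic problem for an ultrapower is due to Avni and Meiri \cite{AM23,AM25}, and the use of tori follows Prasad and Rapinchuk \cite{PR96}. The proof in \cite{AM23} needs Artin's primitive root conjecture at this point. We avoid it by pairing with the powers of an integral element of the torus and applying Lemma \ref{lem:order}. This is related to the use of coprime exponents by Carter and Keller \cite{CK}.

In \S\ref{sec:path} we halve the dimension repeatedly. The number of halvings is unbounded, but we perform them along a chain of orthogonal subspaces, so that they can be collected into two groups of commuting steps. This plays the role that the argument of Dennis and Vaserstein \cite{DV} plays for $\SL_n(\Z)$. The main theorems are deduced in \S\ref{sec:words}.

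\section{Reduction to a subspace}\label{sec:frames}

We begin with notation and some standard facts, for which \cite{PlR} is a general reference.

\begin{definition}
A \emph{space} consists of a number field $K$ with an archimedean place $v_0$, a finite-dimensional right vector space $V$ over an algebra $D$, and a non-degenerate form $h$ on $V$, of one of the following kinds:
\begin{enumerate}
\item $D=K$ and $h$ is symmetric;
\item $D$ is a quaternion division algebra over $K$, and $h$ is hermitian or skew-hermitian for the canonical involution.
\end{enumerate}
We require that $K$ has archimedean places other than $v_0$, that all of them are real, and that $h$ is definite at each of them. These are the \emph{definite places}.

The group $G_V$ is the isometry group of $h$ in the hermitian case, and $\Spin(h)$ otherwise. The \emph{index} $\ind V$ is the largest $j$ such that $V\otimes K_{v_0}$ contains a hyperbolic subspace of dimension $2j$ over $D\otimes K_{v_0}$. The space is \emph{balanced} if $\dim V=2\ind V$.
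\end{definition}

The form $h$ is anisotropic, so every subspace $W\subseteq V$ is again a space. We identify $G_W$ with the pointwise stabilizer of $W^\perp$ in $G_V$. Groups of orthogonal subspaces commute. We have $\ind W^\perp\ge\ind V-\dim W$, and over $K_{v_0}$ the space $V$ represents every form of dimension at most $\ind V$. By weak approximation, for every $j\le\ind V$ there is a balanced subspace of index $j$. Its orthogonal complement has index $\ind V-j$.

Let $\A$ be the ring of adeles of $K$ away from $v_0$, and let $\A_f$ be the ring of finite adeles. If $\ind V\ge3$, then $G_V(K)$ is dense in $G_V(\A)$ by strong approximation. A \emph{congruence subgroup} of $G_V$ is a group $G_V(K)\cap U$, with $U$ compact and open in $G_V(\A_f)$. An \emph{arithmetic subgroup} is a subgroup of $G_V(K)$ commensurable with a congruence subgroup.

The following theorem combines results of Kneser, Harder, Chernousov and Borovoi; see \cite[Chapter 6]{PlR} and \cite{Bv93,Bv96}.

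\begin{theorem}\label{thm:HP}
Let $Z$ be a homogeneous space of a simply connected semisimple $K$-group $H$. Assume that the geometric stabilizers are trivial, or are semisimple and simply connected. If $Z$ has points over all archimedean completions, then $Z(K)$ is non-empty and satisfies weak approximation. Moreover, $H(K_p)$ is transitive on $Z(K_p)$ for every prime $p$.
\end{theorem}

\begin{lemma}\label{lem:approx}
Let $a\in V^j$ be linearly independent, let $k\ge0$, and assume that $j+k\le\ind V-3$. Let $Z$ be one of the following varieties:
\begin{enumerate}
\item $\{g\in G_V\mid ga=b\}$, where $b\in V^j$ has the same Gram matrix as $a$;
\item the variety of $z\in V^k$ for which $(a,z)$ has a prescribed invertible Gram matrix.
\end{enumerate}
Then $Z(K)$ is dense in $Z(\A)$.
\end{lemma}

\begin{proof}
Assume that $Z(\A)\neq\emptyset$. In both cases $Z$ is a homogeneous space of $H=G_{a^\perp}$, as in Theorem \ref{thm:HP}. It has a $K_{v_0}$-point. In (1), this follows from Witt's theorem, since determinants and spinor norms can be corrected on the isotropic space $a^\perp\otimes K_{v_0}$. In (2), it follows from $\ind a^\perp\ge k$. Hence $Z(K)\neq\emptyset$.

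The group $H(\A)$ is transitive on $Z(\A)$. Here we use Theorem \ref{thm:HP} at the primes, Witt's theorem at the definite places, and Lang's theorem with Hensel's lemma for the integral points at almost all primes. The lemma now follows from strong approximation for $H$.
\end{proof}

Fix a lattice $\cL\subset V$ over a maximal order of $D$. For almost all primes $p$, the lattice $\cL_p$ is unimodular, $p$ is odd, and $D$ splits at $p$. Let $G_V(O_p)$ be the stabilizer of $\cL_p$. A tuple of vectors is \emph{$p$-primitive} if it is a part of a basis of $\cL_p$. The next lemma is Witt's theorem for unimodular quadratic and symplectic lattices over a local ring (see \cite[\S4]{Kn02} for the quadratic case). The quaternionic cases reduce to these by Morita equivalence.

\begin{lemma}\label{lem:witt}
Let $p$ be as above and let $2j+6\le\dim V$. Every integral $j\times j$ matrix with the symmetry of $h$ is the Gram matrix of a $p$-primitive $j$-tuple, and $G_V(O_p)$ is transitive on such tuples. Consequently, a shorter $p$-primitive tuple can be extended to a $p$-primitive $j$-tuple with any compatible integral Gram matrix.
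\end{lemma}

\begin{proposition}\label{prop:frame}
Let $\dim V\ge32$, and let $X\subset V$ be a subspace of dimension $k$ with $3k+3\le\ind V$. Let $\Gamma$ be an arithmetic subgroup of $G_V$, and let $\Lambda$ be a congruence subgroup of $G_{X^\perp}$. Let $w\ne1$ and $\kappa=\kappa(w,\dim V)$. Then $w(\Gamma)^{\kappa+4}\Lambda$ contains a congruence subgroup of $G_V$.
\end{proposition}

\begin{proof}
Write $G=G_V$. Choose a congruence subgroup $\Gamma_0=G(K)\cap\prod U_p$ with $\Gamma_0\cap G_{X^\perp}\subseteq\Lambda$. After shrinking $\Gamma$, we may assume that it is a normal subgroup of $\Gamma_0$. Then $w(\Gamma)$ is invariant under conjugation by $\Gamma_0$. Let $x\in V^k$ be a basis of $X$. It is enough to show that $\gamma x\in w(\Gamma)^{\kappa+4}x$ for all $\gamma$ in some congruence subgroup of $\Gamma_0$.

By Borel's theorem \cite{Bo}, $w(\Gamma)$ is Zariski dense in $G$. Choose $\omega\in w(\Gamma)$ such that $(x,z_0)$ is independent, where $z_0=\omega x$. Let $S$ consist of the definite places and finitely many primes. We take $S$ so large that, for $p\notin S$, Lemma \ref{lem:witt} applies, $U_p=G(O_p)$, and the tuples $x$ and $(x,z_0)$ are integral with unimodular Gram matrices. Put $U_v=G(K_v)$ at the definite places, and $U_S=\prod_{v\in S}U_v$.

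Let $\cO$ be the set of $g\in U_S$ with the following property. At every $v\in S$ there is $z$ such that $(x,gx,z)$ has an invertible Gram matrix and
\begin{equation}\label{eq:orbit}
(x,z)\in U_v\cdot(x,z_0),\qquad (gx,z)\in U_v\cdot(x,z_0).
\end{equation}
This is a condition on $gx$. It is an open condition, because the Gram map is a submersion at the tuples in question, and $U_v$-orbits are open among the tuples with a given invertible Gram matrix. The set $\cO$ is non-empty, since for a Zariski-generic $g\in U_S$ fixing $z_0$ we can take $z=z_0$.
\medskip

{\bf Step A:} \emph{If $\delta\in\Gamma_0\cap\cO$ and $(x,\delta x)$ is $p$-primitive for all $p\notin S$, then $\delta x\in w(\Gamma)^2x$.}

Put $y=\delta x$, and consider the variety of $z\in V^k$ with
\[
h(z,z)=h(z_0,z_0),\qquad h(z,x)=h(z,y)=h(z_0,x).
\]
These equations prescribe the Gram matrix of $(x,y,z)$, which is invertible since $\delta\in\cO$. At the places of $S$ there are solutions satisfying \eqref{eq:orbit}. At $p\notin S$ there are integral solutions, by Lemma \ref{lem:witt}. Any integral solution at such $p$ satisfies \eqref{eq:orbit}, because $(x,z)$ and $(y,z)$ have unimodular Gram matrices and are therefore $p$-primitive.

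By Lemma \ref{lem:approx}(2), some rational solution $z$ satisfies \eqref{eq:orbit} at all places other than $v_0$. By Lemma \ref{lem:approx}(1), there are $g_1,g_2\in\Gamma_0$ with $g_1(x,z_0)=(x,z)$ and $g_2(x,z_0)=(y,z)$. Then $g_1\omega g_1^{-1}x=z=g_2\omega g_2^{-1}y$, which proves the claim.
\medskip

{\bf Step B:} \emph{If $\gamma\in\Gamma_0\cap\cO\cO^{-1}$, then $\gamma x\in w(\Gamma)^4x$.}

Let $Y$ be the span of $x$ and $\gamma x$, and let $a$ be a basis of $Y$. By strong approximation, there is $\delta'\in\Gamma_0\cap\cO\cap\gamma\cO$ such that $(a,\delta'x)$ is independent. Consider the variety of $u\in V^k$ for which $(a,u)$ has the same Gram matrix as $(a,\delta'x)$.

For $p\notin S$, Lemma \ref{lem:witt} gives a point $u$ of this variety that extends a basis of $\cL_p\cap Y_p$ to a $p$-primitive tuple. For almost all $p$, every integral point has this property. By Lemma \ref{lem:approx}(2), there is a rational point $u$ that has this property for all $p\notin S$ and is close to $\delta'x$ at $S$. In particular, $(x,u)$ and $(\gamma x,u)$ are $p$-primitive for all $p\notin S$.

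By Lemmas \ref{lem:witt} and \ref{lem:approx}(1), we have $u=\delta x$ for some $\delta\in\Gamma_0$. Both $\delta$ and $\gamma^{-1}\delta$ satisfy the assumptions of Step A. Hence $u\in w(\Gamma)^2x$ and $u\in\gamma w(\Gamma)^2x=w(\Gamma)^2\gamma x$, and the claim follows.
\medskip

{\bf Step C:} The set $\cO\cO^{-1}$ contains $\mathcal N_f\times\mathcal N_\infty$, where $\mathcal N_f$ is an open subgroup of the non-archimedean part of $U_S$ and $\mathcal N_\infty$ is an identity neighborhood in the archimedean part. Let $\Gamma'$ be the congruence subgroup of $\Gamma_0$ defined by $\mathcal N_f$. The archimedean part of $U_S$ is compact and connected, so $\Gamma\cap\Gamma'$ is dense in it. By the definition of $\kappa$, for every $\gamma\in\Gamma'$ there is $\nu\in w(\Gamma\cap\Gamma')^\kappa$ with $\nu^{-1}\gamma\in\cO\cO^{-1}$. Now apply Step B to $\nu^{-1}\gamma$.
\end{proof}

\begin{corollary}\label{cor:shrink}
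Let $W\subseteq V$ be a subspace with $\ind W\ge16$. Let $\Gamma$ be an arithmetic subgroup of $G_V$, and let $\Lambda$ be a congruence subgroup of $G_W$. If $w\ne1$ and
\[
N\ge30\,\kappa(w,\dim W)\,\frac{\dim V}{\ind W},
\]
then $w(\Gamma)^N\Lambda$ contains a congruence subgroup of $G_V$.
\end{corollary}

\begin{proof}
Let $k=\lfloor\ind W/3\rfloor-1$, so that $k\ge\ind W/6$. Choose a chain $W=V_0\subset\cdots\subset V_t=V$ with successive codimensions at most $k$ and with $t\le6\dim V/\ind W$. Each $V_i$ has index at least $\ind W$. Apply Proposition \ref{prop:frame} to $V_1,\ldots,V_t$ in turn, and use $\kappa+4\le5\kappa$.
\end{proof}

\section{Commutators of rational points}\label{sec:rational}

Let $H$ be a simply connected semisimple $K$-group, and let $\Sigma$ be a finite non-empty set of primes. Write $K_\Sigma=\prod_{p\in\Sigma}K_p$. In this section, ``close'' always refers to the topology of $K_\Sigma$.

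We say that $H$ is \emph{$M$-perfect at $\Sigma$} if, for every identity neighborhood $U\subseteq H(K_\Sigma)$, all elements of $H(K)$ that are close enough to $1$ are products of $M$ commutators of elements of $H(K)\cap U$. Suppose that products of $M$ such commutators include all rational points of some non-empty open set $\cO$. By weak approximation, products of $2M$ of them then include all rational points of the identity neighborhood $\cO\cO^{-1}$. We use this remark in both proofs below.

The first proof uses an idea of Platonov and Rapinchuk, namely to write a reduced norm as a quotient of norms from two subfields; see \cite[Chapter 9]{PlR}.

\begin{lemma}\label{lem:quaternion}
Let $Q$ be a quaternion division algebra over $K$, and assume that $\Sigma$ contains the primes at which $Q$ ramifies. Then $H=\SL_1(Q)$ is $6$-perfect at $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Omega$ be an arbitrarily small compact open subgroup of $(Q\otimes K_\Sigma)^\times$, and put $H_0=H(K)\cap\Omega$. Choose $a_0,b_0\in H(K_\Sigma)\cap\Omega$ such that the commutator map is a submersion at $(a_0,b_0)$ and $[a_0,b_0]$ is non-central. Let $x\in H(K)$ be close to $[a_0,b_0]$. We show that $x\in\Com(H_0)^3$.

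The equation $aba^{-1}b^{-1}=x$ has a solution in $H(K_\Sigma)$ close to $(a_0,b_0)$. It says that $b$ conjugates $a^{-1}$ to $a^{-1}x$, so it implies
\[
\Nrd(a)=1,\qquad\Trd\big(\bar a(x-1)\big)=0.
\]
These equations ask for a representation of $1$ by a ternary subform of the norm form of $Q$. This subform is isotropic where $Q$ splits, and is positive definite at the ramified real places. By the Hasse--Minkowski theorem and weak approximation, there is a rational solution $a\in H_0$ close to the local one. Given $a$, the equation $ba^{-1}=a^{-1}xb$ is linear in $b$. So there is $b\in Q^\times\cap\Omega$, close to $b_0$, with $[a,b]=x$. The element $\mu=\Nrd(b)$ is close to $1$.

It remains to get rid of the norm of $b$. Let $F=K(a)$. Let $S$ be a finite non-empty set of places that split $Q$, disjoint from $\Sigma$. We include in $S$ all archimedean places that split $Q$, and all primes outside $\Sigma$ at which $F$ ramifies or $\mu$ is not a unit. Non-central elements of $\SL_2(K_v)$ are commutators. Hence, by weak approximation, there are $c,d\in H_0$ such that $a'=a[c,d]$ generates a quadratic field $F'$ that is split at $S$. Consider the equation
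\[
\Nrd(z)=\mu\Nrd(z'),\qquad z\in F^\times,\ z'\in F'^\times.
\]
It is solvable at $S$ because $F'$ splits there. At $\Sigma$ it has the solution $(\sqrt\mu,1)$. At all other places $\mu$ is a norm from $F$. By the Hasse--Minkowski theorem and weak approximation, there is a rational solution with $z,z'\in\Omega$.

Now $b=ez'^{-1}z$ with $e\in H_0$. Since $z$ commutes with $a$ and $z'$ commutes with $a'$,
\[
bab^{-1}=e\cdot a\,[c,d]\,[z'^{-1}dz',z'^{-1}cz']\cdot e^{-1}.
\]
The element $z'$ normalizes $H_0$, so $x^{-1}=bab^{-1}a^{-1}\in\Com(H_0)^3$.
\end{proof}

\begin{definition}
A space $W$ is \emph{basic} if it is balanced of dimension $32$ and $G_W$ is an inner form of a split group.
\end{definition}

Every space $V$ of index at least $64$ has a basic subspace. To see this, take a subspace $W'$ of dimension 16, and take $c\in K^\times$ that is positive at the definite places and negative at $v_0$ if $v_0$ is real. The form $W'\perp cW'$ is basic, and $V$ represents it by Theorem \ref{thm:HP}.

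\begin{proposition}\label{prop:rational}
There is an absolute constant $M_0$ with the following property. For every basic space $W$ there is a finite non-empty set of primes $\Sigma$, such that $G_W$ splits at all other primes and is $M_0$-perfect at $\Sigma$. Moreover, each of the $M_0$ commutators can be taken inside a group $G_X(K)$ with $\dim X\le4$.
\end{proposition}

\begin{proof}
We consider four kinds of pairs $W_0\subset W$. The third one is auxiliary: it is not a space in the sense of \S\ref{sec:frames}, and its groups are special unitary groups.
\begin{enumerate}
\item[(a)] $W$ is basic and quadratic. The subspace $W_0$ is a multiple of the norm form of a quaternion algebra $Q$ that ramifies at the definite places and splits at $v_0$. Then $G_{W_0}=\SL_1(Q)\times\SL_1(Q)$.
\item[(b)] $W$ is basic and hermitian, and $W_0$ is a line. Then $G_{W_0}=\SL_1(D)$.
\item[(c)] $W=\la1,1,1,d\ra$ and $W_0=\la1,d\ra$ are hermitian forms over a quadratic extension $E/K$. We assume that $W$ is definite at the definite places. At $v_0$, either $E$ splits, or $E$ is complex and $d<0$. Then $G_{W_0}=\SL_1(Q)$ for a quaternion division algebra $Q$.
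\item[(d)] $W$ is basic and skew-hermitian, and $W_0$ is a three-dimensional subspace such that $G_{W_0}$ is the group $\SU(\la1,1,1,d\ra)$ of (c).
\end{enumerate}
For (d), choose a quadratic extension $E$ that splits $D$, is complex at the definite places, and is split at $v_0$ if $D$ is split there. Write $D=(E/K,d)$. Then $E$ and $d$ are as in (c), and the discriminant algebra of $\la1,1,1,d\ra$ is Brauer equivalent to $D$. The exceptional isomorphism $A_3=D_3$ gives the required three-dimensional form over $D$; see \cite[\S10.E and \S15.D]{KMRT}. Over $K_{v_0}$, its group is $\Spin(3,3)$, $\Spin^*(6)$ or $\Spin_6(\C)$. In (a) and (d), we scale $W_0$ so that its signs at the definite places agree with those of $W$. It then embeds in $W$ by Theorem \ref{thm:HP}.

In all four cases, a sphere $\{u\in W_0\mid h(u,u)=\text{const}\ne0\}$ is a homogeneous space of $G_{W_0}$ as in Theorem \ref{thm:HP}. At every archimedean place $v$, the group $G_{W_0}(K_v)$ is transitive on the $K_v$-points of the sphere. Except in case (b), the sphere has such points whenever the constant is a value of $h$ on $W$.

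Let $\Sigma$ contain the primes at which the quaternion algebra above ramifies, and those at which the group of the basic space does not split. We claim the following.
\begin{quote}
Let $W_0\subseteq W_1\subset W_2\subseteq W$, where $W_2$ is the orthogonal sum of $W_1$ and the line spanned by a vector $e$. If $G_{W_0}$ and $G_{W_1}$ are $M$-perfect at $\Sigma$, then $G_{W_2}$ is $4M$-perfect at $\Sigma$.
\end{quote}
A similitude $\iota:W_0\to W_2$ induces an embedding $\iota_*:G_{W_0}\to G_{W_2}$. Over $K_\Sigma$, choose an isometric embedding $\iota_0:W_0\to W_2$ and an element $\sigma_0\in G_{W_0}(K_\Sigma)$ very close to $1$. We choose them generically, so that $y_0=\iota_{0*}(\sigma_0)e-e$ and the projection of $e$ to $\iota_0(W_0)$ both have invertible length. Let $\gamma\in G_{W_2}(K)$ be close to $\iota_{0*}(\sigma_0)$, and put $y=\gamma e-e$.

There is a rational similitude $\iota$, close to $\iota_0$, whose image contains $y$. In case (b) this is clear. In the other cases, Theorem \ref{thm:HP} gives $u\in W_0$ close to $\iota_0^{-1}(y_0)$ with $h(u,u)=h(y,y)$. By Witt's theorem, some isometric embedding takes $u$ to $y$. We then move this embedding close to $\iota_0$ by weak approximation in the connected isometry group of $y^\perp\cap W_2$, which is a rational variety.

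The vectors $e$ and $\gamma e$ have the same projection to $\iota(W_0)^\perp$. Hence their projections to $\iota(W_0)$ have the same non-zero length. By Theorem \ref{thm:HP}, there is $\sigma\in G_{W_0}(K)$, close to $\sigma_0$, with $\iota_*(\sigma)e=\gamma e$. So
\[
\gamma=\iota_*(\sigma)\tau,\qquad\tau\in G_{W_1}(K),
\]
where $\sigma$ and $\tau$ are close to $1$. Since $\iota$ stays near $\iota_0$, the element $\gamma$ is a product of $2M$ commutators of elements in a prescribed identity neighborhood. This holds for all rational $\gamma$ in an open set, and the claim follows.

Lemma \ref{lem:quaternion} and boundedly many applications of the claim settle cases (a), (b) and (c). Case (c) supplies the starting point for case (d). In (a), (b) and (d), all the commutators that we used lie in groups of the form $\iota_*(G_{W_0})$, and $\dim W_0\le4$.
\end{proof}

\section{Proof of Theorem \ref{thm:commutators} in a fixed dimension}\label{sec:fixed}

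This section is devoted to the following proposition.

\begin{proposition}\label{prop:basic}
There is an absolute constant $M$ such that, if $W$ is basic and $\Gamma$ is a congruence subgroup of $G_W$, then $M$ translates of $\Com(\Gamma)^M$ cover some congruence subgroup of $G_W$.
\end{proposition}

We need a lemma on multiplicative orders. If $L/K$ is a Galois extension, we call a prime of $L$ \emph{split} if the prime of $K$ below it splits completely in $L$.

\begin{lemma}\label{lem:order}
Let $L/K$ be a finite Galois extension whose only roots of unity are $\pm1$. Let $b$ be a unit of $L$, let $\fq$ be a non-zero ideal of $L$, and let $N\ge1$. Every ray class modulo $\fq$ contains a product of one or two split primes, modulo each of which the order of $b^2$ is coprime to $N$. These primes can be chosen outside any given finite set.
\end{lemma}

\begin{proof}
Let $L_\fq$ be the ray class field. Since $i\notin L$, every element of $\Gal(L_\fq(i)/L)$ is a product of one or two elements that move $i$. Fix one of these factors, and extend it to $\tau\in\Gal(L^{ab}/L)$.

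For a rational prime $q$, the pointwise stabilizer of $\mu_{q^\infty}$ in $\Gal(L^{ab}/L)$ is closed and of infinite index. So we can choose $\tau$ outside these stabilizers for all odd $q\mid N$. Then there is an odd integer $m$ such that $\tau$ acts non-trivially on the $q$-part of $\mu_m$ for every odd $q\mid N$.

We claim that some lift of $\tau$ to $\Gal(\bar L/L)$ fixes an $m$-th root of $b$. Let $\chi$ be the cyclotomic character modulo $m$, and let $f:\Gal(\bar L/L)\to\Z/m$ be the Kummer cocycle of $b$. The set $I=f(\Gal(\bar L/L^{ab}))$ is a subgroup. For any lift of $\tau$ and any $\sigma$,
\[
(\chi(\sigma)-1)f(\tau)-(\chi(\tau)-1)f(\sigma)=f(\sigma\tau)-f(\tau\sigma)\in I.
\]
The elements $\chi(\sigma)-1$ generate the unit ideal of $\Z/m$, because $\mu_m\cap L$ is trivial. Hence $f(\tau)\in(\chi(\tau)-1)\Z/m+I$. After changing the lift we get $f(\tau)\in(\chi(\tau)-1)\Z/m$, which is the claim.

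By Chebotarev's theorem, there are infinitely many split primes $\fl$ whose Frobenius class in $L_\fq(i,\mu_m,b^{1/m})/L$ is that of this lift. Then $b$ is an $m$-th power modulo $\fl$, and for each odd $q\mid N$ the $q$-part of $m$ does not divide $\mathrm N\fl-1$. So the order of $b$ modulo $\fl$ is not divisible by $q$. Finally, $\mathrm N\fl\equiv3\pmod4$, so the order of $b^2$ is odd.
\end{proof}

\subsection*{Setup}
Let $W$ be basic, let $G=G_W$, and let $\Sigma$ be as in Proposition \ref{prop:rational}. We may shrink $\Gamma$ and assume that $\Gamma=G(K)\cap U$, where $U=\prod U_p$. At each $p\notin\Sigma$, fix an identification of $G$ with the split Chevalley group, in such a way that $U_p=G(O_p)$ for almost all $p$. Call $p$ \emph{good} if $p\notin\Sigma$, $p\nmid6$ and $U_p=G(O_p)$. Put
\[
\overline G=\{g\in G(\A_f)\mid g_p\in U_p\text{ for all }p\in\Sigma\},\qquad\Delta=G(K)\cap\overline G.
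\]
The group $\Delta$ is dense in $\overline G$.

At a good prime, every element of $U_p$ is a product of boundedly many root elements, and each of these is a commutator in $U_p$. In any compact open subgroup of $G(K_p)$, the products of two commutators contain an identity neighborhood. Therefore there is an open subgroup $U'=\prod U'_p$ of $U$, with $U'_p=U_p$ at good primes, such that:
\begin{itemize}
\item every element of $U'$ is a product of boundedly many commutators in $U$;
\item every element of $G(K)$ that lies in $U'_p$ for all $p\in\Sigma$ is a product of $M_0$ commutators in $\Delta$, as in Proposition \ref{prop:rational}.
\end{itemize}
The bounds are absolute. Put $\Gamma'=G(K)\cap U'$.

Assume that Proposition \ref{prop:basic} is false. Choose a counterexample for each $M$, and replace all the objects above by their ultraproducts. The root system of $G$ can be assumed to be constant. From now on, finite sets of primes, ideals, field extensions, neighborhoods and exponents are internal, that is, they are ultraproducts of such objects. By \L o\'s's theorem, approximation theorems, class field theory and the results proved so far apply to them. In contrast, commutator subgroups and homology groups are those of abstract groups, so the words that appear in them have ordinary finite length. We use the term \emph{standard} for ordinary finiteness. Let
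\[
\varphi:\Gamma\longrightarrow A=\Gamma/[\Gamma,\Gamma]
\]
be the abelianization map, with $A$ written additively.

We will show that $\varphi(\Gamma')$ is a standard finite group. Then $\Gamma'\subseteq\bigcup_k\Com(\Gamma)^kF$ for a standard finite set $F$. By countable saturation a single $k$ suffices, and this contradicts the choice of the counterexamples.

\subsection*{Step 1: Conjugation}
We claim that for every $g\in\Delta$ there is an open subgroup $U(g)\subseteq U\cap g^{-1}Ug$ such that
\begin{equation}\label{eq:central}
\varphi(g\gamma g^{-1})=\varphi(\gamma)\qquad\text{for all }\gamma\in\Gamma\cap U(g).
\end{equation}
The elements with this property form a group containing $\Gamma$. Since $\Gamma$ is dense in $U$, Proposition \ref{prop:rational} shows that $\Delta$ is generated by $\Gamma$ and by elements $g\in G_X(K)$ with $\dim X\le4$. For such $g$, put $\Gamma_1=\Gamma\cap g^{-1}\Gamma g$. Both sides of \eqref{eq:central} are homomorphisms on $\Gamma_1$. They vanish on $\Com(\Gamma_1)$ and agree on $\Gamma_1\cap G_{X^\perp}$. Since $\ind W=16$, Proposition \ref{prop:frame} applies, and shows that they agree on a congruence subgroup.

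The group $U(g)$ can be chosen to depend only on the coset $Ug$. Since $\overline G=U\Delta$, this defines $U(g)$ for every $g\in\overline G$.

\subsection*{Step 2: A homomorphism on the Schur multiplier}
Let $\rho$ be a product of commutators in a free group of standard rank $m$, and let $g\in\overline G^m$ satisfy $\rho(g)=1$. If $g'\in\Delta^m$ is close to $g$, then $\rho(g')\in\Gamma$. Define
\[
\Theta(\rho,g)=\varphi(\rho(g')).
\]
This does not depend on $g'$. Indeed, suppose that each $g'_i$ is replaced by $g'_i\gamma_i$, with $\gamma_i\in\Gamma$ close to $1$. Then $\rho(g')$ is multiplied by conjugates of the $\gamma_i^{\pm1}$, the conjugating elements being values of initial subwords of $\rho$. Every letter has exponent sum zero in $\rho$, so these factors cancel under $\varphi$, by \eqref{eq:central}.

By \eqref{eq:central} again, $\Theta$ vanishes on the commutator of any word with any relation. So Hopf's formula shows that $\Theta$ defines a homomorphism
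\[
\Theta:H_2(\overline G,\Z)\longrightarrow A.
\]
It vanishes on the image of $H_2(\Delta,\Z)$, since there we can take $g'=g$. It vanishes on the image of $H_2(U,\Z)$, since there $g'\in\Gamma^m$.

Let $P$ be a finite set of primes disjoint from $\Sigma$. Put $K_P=\prod_{p\in P}K_p$, $U_P=\prod_{p\in P}U_p$ and $U^P=\prod_{p\notin P}U_p$. The group $G(K_P)$ is perfect, because each of its elements is a product of boundedly many root elements. Therefore
\begin{equation}\label{eq:kunneth}
H_2(U^P\times G(K_P),\Z)=H_2(U^P,\Z)\oplus H_2(G(K_P),\Z),
\end{equation}
and $\Theta$ vanishes on the first summand.

Let $\gamma\in\Gamma'$. Write $\gamma=\xi(y)=\xi'(u)$, where $\xi$ and $\xi'$ are products of commutators, $y$ is a tuple in $\Delta$, and $u$ is a tuple in $U$. The value of $\Theta$ on the relation $\xi(y)\xi'(u)^{-1}$ is $\varphi(\gamma)$. For large $P$, this relation lies in $U^P\times G(K_P)$. So it is enough to show that the groups $\Theta(H_2(G(K_P),\Z))$, as $P$ varies, generate a standard finite group.

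\subsection*{Step 3: Symbols}
Let $T_0$ be the diagonal torus of the split group, and let $T_0^{ad}$ be its image in the adjoint group $G^{ad}$. Let $B$ be the Weyl-invariant form on cocharacters for which $B(\alpha^\vee,\alpha^\vee)=2$ when $\alpha$ is a long root. For a cocharacter $\lambda$ of $T_0^{ad}$, the functional $\chi_\lambda=B(\lambda,\cdot)$ is a character of $T_0$. The same notation applies to any maximal torus. Fix a long simple root $\alpha$, and let $\varpi$ be the corresponding fundamental coweight. Then $\chi_\varpi(\alpha^\vee(b))=b$.

\begin{lemma}\label{lem:symbols}
Let $R=K_P$.
\begin{enumerate}
\item The group $H_2(G(R),\Z)$ is generated by symbols $\{a,b\}$, with $a,b\in R^\times$. They are bimultiplicative and antisymmetric, and $\{a,1-a\}=0$ whenever $1-a\in R^\times$.
\item The group $G^{ad}(R)$ acts trivially on $H_2(G(R),\Z)$. Hence, if $t\in G^{ad}(R)$ centralizes $s\in G(R)$, we can define
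\[
\la t,s\ra=t(\tilde s)\tilde s^{-1}\in H_2(G(R),\Z),
\]
where $\tilde s$ is any lift of $s$ to the universal central extension. This pairing is bimultiplicative and invariant under conjugation.
\item With a suitable sign convention, $\la\lambda(a),s\ra=\{a,\chi_\lambda(s)\}$ for $s\in T_0(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $R$ is replaced by one of its residue fields $F$. This field has characteristic zero. Every five-dimensional quadratic form over $F$ is isotropic, because this holds over each $K_p$. So $I^3F=0$, where $IF$ is the fundamental ideal of the Witt ring.

By Matsumoto's theorem \cite{Ma}, $H_2(G(F),\Z)=K_2(F)$ in the non-symplectic cases. In the symplectic case, $H_2(G(F),\Z)$ maps onto $K_2(F)$ with kernel $I^3F$ \cite[\S6]{Su}, so the same equality holds. This gives (1). The element $\lambda(a)$ acts on the Steinberg group by $x_\beta(u)\mapsto x_\beta(a^{\la\beta,\lambda\ra}u)$. Applying this to the standard lifts of the elements $\beta^\vee(b)$ gives the formula in (3). By bimultiplicativity, $T_0^{ad}(F)$ then fixes the symbols, and (2) follows.

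The ring $R$ is von Neumann regular. For a maximal ideal $\mathfrak m$, the field $R/\mathfrak m$ is the direct limit of the factors $eR$, where $e\notin\mathfrak m$ is an idempotent. Homology commutes with direct limits, and $H_2$ of a product of two perfect groups is the direct sum of their $H_2$'s. So an equality in $H_2$ that holds over $R/\mathfrak m$ holds over some $eR$ with $e\notin\mathfrak m$. By the compactness of $\operatorname{Spec}R$, the assertions pass from the residue fields to $R$.
\end{proof}

Write $[t,s]_P=\Theta(\la t,s\ra)$ and $(a,b)_P=\Theta(\{a,b\})$. Both are additive with respect to partitions of $P$ into a standard number of parts. If $s=\xi(y)$, where $\xi$ is a product of commutators, then $\la t,s\ra$ is the class of the relation $\xi(tyt^{-1})\xi(y)^{-1}$. Since $\Theta$ vanishes on $H_2(U,\Z)$, we get
\begin{equation}\label{eq:vanish}
[t,s]_P=0\quad\text{if $s$ is a product of commutators in }U_P\cap t^{-1}U_Pt.
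\end{equation}

We apply this to $(a,b)_P=[\varpi(a),\alpha^\vee(b)]_P$. It shows that, for fixed $a$, the homomorphism $b\mapsto(a,b)_P$ has an open kernel. By antisymmetry, the same is true in the first variable. It also shows that $(u,u')_p=0$ if $p$ is good and $u,u'$ are units.

Let $p$ be good, with uniformizer $\pi$ and residue field $\F_p$. For a unit $z$ we have $(\pi,1-\pi z)_p=-(z,1-\pi z)_p=0$. Every principal unit either has the form $1-\pi z$ or is a quotient of two elements of this form. So we get a homomorphism
\[
\theta_p:\F_p^\times\to A,\qquad\theta_p(u\bmod p)=(\pi,u)_p,
\]
which does not depend on $\pi$.

\subsection*{Step 4: Reciprocity}
Let $t\in G^{ad}(K)$ centralize $s\in G(K)$, and let $P$ be disjoint from $\Sigma$. Assume that, for every $p\notin P$, the element $t$ normalizes $U_p$ and $s\in U'_p$. We claim that
\begin{equation}\label{eq:reciprocity}
[t,s]_P=0.
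\end{equation}
Write $s=\xi(y)$, where $y$ is a tuple in $\Delta$. Since $t$ normalizes $\Delta$, the relation $\xi(tyt^{-1})\xi(y)^{-1}$ defines a class in $H_2(\Delta,\Z)$, on which $\Theta$ vanishes. Choose $P'\supseteq P$, disjoint from $\Sigma$, such that $y$ lies in $U^{P'}\times G(K_{P'})$. By \eqref{eq:kunneth}, $[t,s]_{P'}=0$. By \eqref{eq:vanish}, $[t,s]_{P'\smallsetminus P}=0$. This proves \eqref{eq:reciprocity}.

We use \eqref{eq:reciprocity} as follows. Let $T$ be a maximal $K$-torus of $G$ that splits at the primes of $P$, and let $L$ be its splitting field. Then $L/K$ is Galois of standard degree. Let $\Xi$ be the set of cocharacters of $T^{ad}$ that have the same length as $\varpi$. Its size is standard and does not depend on $T$. For $\lambda\in\Xi$ and $c\in L^\times$, put
\[
t_\lambda(c)=\mathrm N_{L/K}(\lambda(c))\in T^{ad}(K).
\]
If $p\notin\Sigma$ splits completely in $L$, then $T$ is conjugate to $T_0$ over $K_p$. So, for $s\in T(K)$, Lemma \ref{lem:symbols} gives
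\begin{equation}\label{eq:local}
[t_\lambda(c),s]_p=\sum_{\fp\mid p}(c,\chi_\lambda(s))_p,
\end{equation}
where in the term of $\fp$ both arguments are viewed in $L_\fp=K_p$. The same formula holds simultaneously for the primes of $P$, with the sum indexed by $\Gal(L/K)$.

The normalizer of $U_p$ in $T^{ad}(K_p)$ is open, and for almost all $p$ it contains the maximal compact subgroup. Hence there is an ideal $\fq$ of $L$, coprime to $P$, with the following property: if $c\equiv1\pmod\fq$ and $c$ is a unit above a prime $p\notin P$, then $t_\lambda(c)$ normalizes $U_p$. We take $\fq$ to be divisible by all the primes outside $P$ that are not good. Note that $\fq$ does not depend on $s$.

Suppose now that $s\in T(K)\cap\Gamma'$, and that $P$ is a standard finite set of good primes. Then $\chi_\lambda(s)$ is a unit of $L$. For a split prime $\fl\nmid\fq$ of $L$ that lies over a good prime $\ell$, put
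\[
Z_{s,\lambda}(\fl)=\theta_\ell(\chi_\lambda(s)\bmod\fl).
\]
Apply \eqref{eq:reciprocity} and \eqref{eq:local} to elements $c\equiv1\pmod\fq$ whose divisor involves a standard number of such primes, with exponents $\pm1$. We find that $Z_{s,\lambda}$ respects the relations among these primes in the ray class group modulo $\fq$. Every ray class contains such primes, so
\begin{equation}\label{eq:ray}
Z_{s,\lambda}\text{ is induced by a homomorphism from the ray class group modulo }\fq\text{ to }A.
\end{equation}

\subsection*{Step 5: Finiteness}
The proposition follows from three claims.
\medskip

{\bf Claim A:} \emph{Every $(a,b)_P$ is a sum of a standard number of values of the maps $\theta_\ell$.}

Choose a regular element $s_0\in T_0(K_P)$ with $\chi_\varpi(s_0)$ close to $b$. By strong approximation, choose $s\in G(K)$ that is close to $s_0$ at $P$ and lies in $U'_p$ for all $p\notin P$. Its centralizer $T$ splits at $P$. For each $p\in P$, fix a prime $\fp$ of $L$ above it. There is $\lambda_p\in\Xi$ such that the element $b'_p=\chi_{\lambda_p}(s)$ of $L_\fp$ is close to $b_p$. Thus $(a,b)_P=(a,b')_P$.

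Fix $\lambda\in\Xi$, and let $P_\lambda=\{p\in P\mid\lambda_p=\lambda\}$. By Dirichlet's theorem, there is $c\in L^\times$ such that:
\begin{itemize}
\item $c$ is close to $a_p$ at $\fp$ for $p\in P_\lambda$, and is close to $1$ at all other primes above $P$;
\item $c\equiv1\pmod\fq$;
\item away from $P$, the divisor of $c$ is a single split prime $\fl$, lying over a good prime $\ell$.
\end{itemize}
By \eqref{eq:reciprocity} for $P\cup\{\ell\}$ and by \eqref{eq:local},
\[
(a,b')_{P_\lambda}+\theta_\ell(\chi_\lambda(s)\bmod\fl)=0.
\]
Summing over $\lambda\in\Xi$ proves the claim.
\medskip

{\bf Claim B:} \emph{For every good prime $p$, the map $\theta_p$ vanishes on squares.}

Let $x\in\F_p^\times$. By strong approximation, there is a regular element $\varepsilon\in\Gamma'$ whose centralizer $T$ splits at $p$, such that $\chi_\lambda(\varepsilon)\equiv x\pmod\fp$ for some $\lambda\in\Xi$ and some $\fp\mid p$.

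We can also arrange that $\pm1$ are the only roots of unity in $L$. Indeed, $K$ has a real place, and only finitely many roots of unity $\zeta\ne\pm1$ have degree at most the order of the Weyl group over $K$. For each of them, choose a good prime other than $p$ that does not split completely in $K(\zeta)$, and require that $T$ split at this prime.

Apply Lemma \ref{lem:order} to $b=\chi_\lambda(\varepsilon)$, to $N=|\F_p^\times|$, and to the ray class of $\fp$. We get one or two primes $\fl_j$ whose product is in the class of $\fp$, and such that the order of $b^2$ modulo each $\fl_j$ is coprime to $N$. Choose an integer $e\equiv1\pmod N$ that is divisible by these orders. The integer $e$ need not be standard, but $s=\varepsilon^{2e}$ is an element of $T(K)\cap\Gamma'$, and $\fq$ does not depend on $s$. By \eqref{eq:ray},
\[
\theta_p(x^2)=Z_{s,\lambda}(\fp)=\sum_jZ_{s,\lambda}(\fl_j)=0,
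\]
where the last equality holds because $\chi_\lambda(s)=b^{2e}\equiv1\pmod{\fl_j}$.
\medskip

{\bf Claim C:} \emph{The values of all the maps $\theta_p$ generate a group of order at most $2^{|\Xi|}$.}

It is enough to consider a standard finite set $P$ of good primes. Choose a regular $\varepsilon\in\Gamma'$ whose centralizer splits at $P$, such that for each $p\in P$ there are $\lambda\in\Xi$ and $\fp\mid p$ for which $\chi_\lambda(\varepsilon)$ is a non-square modulo $\fp$. By Claim B, $Z_{\varepsilon,\lambda}(\fp)$ generates the image of $\theta_p$. So it suffices to show that each homomorphism $Z_{\varepsilon,\lambda}$ has at most two values.

By Chebotarev's theorem, all ray classes in some subgroup of index at most two contain split primes modulo which $\chi_\lambda(\varepsilon)$ is a square. By Claim B, $Z_{\varepsilon,\lambda}$ vanishes on this subgroup. This proves the claim.
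\medskip

By Lemma \ref{lem:symbols}(1) and Claims A and C, the groups $\Theta(H_2(G(K_P),\Z))$ generate a standard finite group. By Step 2, it contains $\varphi(\Gamma')$. This completes the proof of Proposition \ref{prop:basic}.\qed

\section{Proof of Theorem \ref{thm:commutators}}\label{sec:path}

Let $V$ be balanced of index $m\ge64$, and let $\Gamma$ be a congruence subgroup of $G_V$. Let $t$ be the largest integer with $2^{t+3}\le m/4$, and put $m_i=2^{t-i+4}$ for $1\le i\le t$. Then $m_t=16$, $m_1>m/8$ and $\sum m_i\le m/2$. So we can choose mutually orthogonal balanced subspaces $V_1,\ldots,V_t$ of indices $m_1,\ldots,m_t$, with $V_t$ basic. (Choose $V_t$ first.) For $i<t$, put
\[
H_i=\Gamma\cap G_{V_i\perp V_{i+1}}.
\]

By Proposition \ref{prop:basic}, there are a congruence subgroup $\Lambda_t$ of $G_{V_t}$ and a set $F$ of size at most $M$ such that $\Lambda_t\subseteq\Com(\Gamma)^MF$. Apply Corollary \ref{cor:shrink}, for the commutator word, to the pairs $V_{i+1}\subset V_i\perp V_{i+1}$ with $i=t-1,\ldots,1$. We get congruence subgroups $\Lambda_i$ of $G_{V_i}$ with
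\[
\Lambda_i\subseteq\Com(H_i)^{180}\Lambda_{i+1}.
\]
One more application, to $V_1\subset V$, gives a congruence subgroup $\Gamma'$ of $G_V$ with $\Gamma'\subseteq\Com(\Gamma)^{480}\Lambda_1$. Thus every $\gamma\in\Gamma'$ can be written as
\[
\gamma=\nu_0\,\nu_1\cdots\nu_{t-1}\,\gamma_t,\qquad\nu_0\in\Com(\Gamma)^{480},\quad\nu_i\in\Com(H_i)^{180},\quad\gamma_t\in\Lambda_t.
\]

The groups $H_i$ and $H_j$ commute if $|i-j|\ge2$. Suppose that elements of a group are attached to the vertices of a tree, and that elements at non-adjacent vertices commute. Then their products in any two orders are conjugate \cite[Chapter V, \S6.1, Lemma 1]{Bou}. Hence $\nu_1\cdots\nu_{t-1}$ is conjugate in $\Gamma$ to
\[
\prod_{i\text{ odd}}\nu_i\ \cdot\prod_{i\text{ even}}\nu_i.
\]
If $a_i,b_i$ belong to pairwise commuting subgroups, then $\prod[a_i,b_i]=[\prod a_i,\prod b_i]$. So each of the two products above lies in $\Com(\Gamma)^{180}$. We conclude that $\Gamma'\subseteq\Com(\Gamma)^{840+M}F$.\qed

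\section{Proof of Theorems \ref{thm:finite}, \ref{thm:every} and \ref{thm:main}}\label{sec:words}

The next lemma is a variant of a lemma in \cite[\S2]{AM19}.

\begin{lemma}\label{lem:cover}
Let $Y$ be a symmetric subset of a group, with $1\in Y$. If a subgroup $H$ is covered by $C$ right translates of $Y$, then $Y^{6C}$ contains a subgroup of $H$ of index at most $C$.
\end{lemma}

\begin{proof}
Put $Y_1=Y^2\cap H$. Then $H$ is covered by at most $C$ translates $Y_1h$ with $h\in H$. Suppose that for every $0\le j\le C$ there is $g_j\in Y_1^{3j+1}\smallsetminus Y_1^{3j}$. Two of these elements, $g_i$ and $g_j$ with $i>j$, lie in the same translate. Then $g_i\in Y_1^2g_j\subseteq Y_1^{3i}$, a contradiction. So $Y_1^{3j}=Y_1^{3j+1}$ for some $j\le C$. This set is the group generated by $Y_1$, and its index in $H$ is at most $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use Margulis' arithmeticity theorem \cite{Mar} and the classification of classical groups \cite[\S2.3]{PlR}. They show that a finite-index subgroup of the lattice is isomorphic to an arithmetic subgroup $\Gamma$ of $G_V$, for some space $V$. The field has a definite place, since otherwise a form of this dimension would be isotropic and the lattice would not be cocompact. It suffices to prove the theorem for $\Gamma$. After shrinking $\Gamma$, we may assume that it is normal in a congruence subgroup $\Gamma_0$.

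Put $m=\ind V$ and $\kappa=\kappa(w,r/4)$. We have $m\ge\lfloor r/2\rfloor\ge64$ and $\dim V\le2n+1$. Choose a balanced subspace $V'\subseteq V$ of index $m$. Inside it, choose orthogonal balanced subspaces $W_1$ and $W_2$ of index $\lfloor m/2\rfloor$. All these spaces have dimension at least $r/4$.

By Corollary \ref{cor:shrink}, there is a congruence subgroup $\Lambda\subseteq\Gamma_0$ of $G_{V'}$ such that
\[
\Lambda\subseteq w(\Gamma)^{130\kappa}\,(\Gamma_0\cap G_{W_i})\qquad\text{for }i=1,2.
\]
Let $a,b\in\Lambda$. Write $a=\nu_1a'$ and $b=\nu_2b'$, with $\nu_i\in w(\Gamma)^{130\kappa}$, $a'\in\Gamma_0\cap G_{W_1}$ and $b'\in\Gamma_0\cap G_{W_2}$. Since $a'$ and $b'$ commute, $[a,b]$ is a product of four $\Gamma_0$-conjugates of the elements $\nu_i^{\pm1}$. Hence
\[
\Com(\Lambda)\subseteq w(\Gamma)^{520\kappa}.
\]

Let $C_1$ be the constant of Theorem \ref{thm:commutators}. Then some congruence subgroup $\Lambda'$ of $G_{V'}$ is covered by $C_1$ translates of $w(\Gamma)^{520\kappa C_1}$. Apply Corollary \ref{cor:shrink} to $V'\subseteq V$ and to $\Lambda'$. We find that some congruence subgroup of $G_V$ is covered by $C_1$ translates of $w(\Gamma)^N$, where
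\[
N=520\kappa C_1+\lceil30\kappa(2n+1)/m\rceil.
\]
Since $r\le n$ and $m\ge r/3$, the number $N$ is at most an absolute multiple of $\kappa n/r$. Lemma \ref{lem:cover} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $w\ne1$. By Theorem \ref{thm:main}, some $w(\Gamma)^k$ contains a finite-index subgroup $H$. The group generated by $w(\Gamma)$ is a finite union of cosets of $H$, and each of them is contained in a power of $w(\Gamma)$.
\end{proof}

For Theorem \ref{thm:every} we need a local statement. Its proof follows the one given for $\SL_n$ in \cite[\S4]{AM19}.

\begin{lemma}\label{lem:local}
For every $w\ne1$ there is $n_0$ with the following property. If $n\ge n_0$ and $O_p$ is the ring of integers of a $p$-adic field, then every element of $\Sp_{2n}(O_p)$ is a product of nine elements of the form $w(g_1,\ldots,g_d)$.
\end{lemma}

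\begin{proof}
Let $k$ be the residue field. For large $n$, every element of the quasisimple group $\Sp_{2n}(k)$ is a product of three values of $w$, by \cite{LST13}. This group is generated by two elements. Lift them to elements $g,h\in\Sp_{2n}(O_p)$, each a product of three values.

Consider the map $(x,y)\mapsto xgx^{-1}\cdot yhy^{-1}$. The image of its differential at $(1,1)$, reduced modulo $p$, is
\[
I=\sum_{u\in\Sp_{2n}(k)}(\Ad u-1)\,\mathfrak{sp}_{2n}(k).
\]
We check in a Chevalley basis that $I$ is the whole Lie algebra. A short root lies in a subsystem of type $A_2$, so its root vector has the form $\pm(\Ad x_\alpha(1)-1)X_\beta$. A long root has the form $2\alpha+\beta$, with $\alpha$ short and $\beta$ long, and then $(\Ad x_\alpha(1)-1)X_\beta=\pm X_{\alpha+\beta}\pm X_{2\alpha+\beta}$. Finally, $(\Ad x_\alpha(1)-1)X_{-\alpha}=H_\alpha-X_\alpha$, and the $H_\alpha$ span the Cartan subalgebra.

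By Hensel's lemma, the products of six values contain a coset of the kernel of $\Sp_{2n}(O_p)\to\Sp_{2n}(k)$. Three more values reach all the other cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Let $n$ be large with respect to $w$, and let $C$ be the constant of Theorem \ref{thm:main}, which we take to be an integer. Then $w(\Gamma_n)^{2C}$ contains a finite-index subgroup $H$.

The congruence kernel of $\Gamma_n$ is trivial. Indeed, for anisotropic groups of type $C_n$ and higher rank, the kernel is central and the Margulis--Platonov conjecture holds, so the kernel is dual to the metaplectic kernel; see \cite{PR08}. The metaplectic kernel is trivial because $\Sp_{2n}(\R)$ is not topologically simply connected \cite{PR96}. Hence $H$ is a congruence subgroup.

The congruence completion of $\Gamma_n$ is $\prod_p\Sp_{2n}(O_p)$. By Lemma \ref{lem:local}, $\Gamma_n=w(\Gamma_n)^9H$, and so $\Gamma_n=w(\Gamma_n)^{2C+9}$.
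\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[AM19]{AM19} N. Avni, C. Meiri, \emph{Words have bounded width in $\SL(n,\Z)$}, Compos. Math. 155 (2019); arXiv:1801.03887.

\bibitem[AM20]{AM20} N. Avni, C. Meiri, \emph{On the model theory of higher rank arithmetic groups}, arXiv:2008.01793.

\bibitem[AM23]{AM23} N. Avni, C. Meiri, \emph{Conjugacy width in uniform higher rank arithmetic groups of orthogonal type}, arXiv:2304.13173.

\bibitem[AM25]{AM25} N. Avni, C. Meiri, \emph{Bounded generation for $\SL_n(\Lambda)$}, arXiv:2504.15383.

\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{The verbal width of acylindrically hyperbolic groups}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Bo]{Bo} A. Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983), 151--164.

\bibitem[Bv93]{Bv93} M. Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993), 217--239.

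\bibitem[Bv96]{Bv96} M. Borovoi, \emph{The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J. Reine Angew. Math. 473 (1996), 181--194.

\bibitem[Bou]{Bou} N. Bourbaki, \emph{Lie groups and Lie algebras, Chapters 4--6}, Springer, 2002.

\bibitem[BM]{BM} M. Burger, N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999), 199--235.

\bibitem[CK]{CK} D. Carter, G. Keller, \emph{Bounded elementary generation of $\SL_n(\mathcal O)$}, Amer. J. Math. 105 (1983), 673--687.

\bibitem[CRRZ]{CRRZ} P. Corvaja, A. Rapinchuk, J. Ren, U. Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022), 1--26.

\bibitem[DV]{DV} R. K. Dennis, L. N. Vaserstein, \emph{On a question of M. Newman on the number of commutators}, J. Algebra 118 (1988), 150--161.

\bibitem[Gv]{Gv} P. Gvozdevsky, \emph{Verbal width in arithmetic Chevalley groups}, arXiv:2401.02934.

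\bibitem[HLS]{HLS} C. Y. Hui, M. Larsen, A. Shalev, \emph{The Waring problem for Lie groups and Chevalley groups}, Israel J. Math. 210 (2015); arXiv:1404.4786.

\bibitem[Kn79]{Kn79} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem[Kn02]{Kn02} M. Kneser, \emph{Quadratische Formen}, Springer, 2002.

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem[LST11]{LST11} M. Larsen, A. Shalev, P. H. Tiep, \emph{The Waring problem for finite simple groups}, Ann. of Math. 174 (2011), 1885--1950.

\bibitem[LST13]{LST13} M. Larsen, A. Shalev, P. H. Tiep, \emph{Waring problem for finite quasisimple groups}, Int. Math. Res. Not. (2013), 2323--2348.

\bibitem[Mar]{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Ma]{Ma} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969), 1--62.

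\bibitem[PlR]{PlR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PR96]{PR96} G. Prasad, A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996), 91--187.

\bibitem[PR08]{PR08} G. Prasad, A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, arXiv:0809.1622.

\bibitem[Su]{Su} A. A. Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory 1 (1987), 5--29.

\bibitem[Th]{Th} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013), 424--433.

\end{thebibliography}

\end{document}
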